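\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{intromain}{Theorem~\ref{thm:main}}
\newtheorem*{introH}{Theorem~\ref{thm:H}}
\newtheorem*{introslope}{Theorem~\ref{thm:slope}}
\newtheorem*{introcount}{Theorem~\ref{thm:count}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\title{A gap in the geography of complex line arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

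\begin{document}

\begin{abstract}
On the blow-up of the complex projective plane at $s$ distinct points, the strict transform of a union of lines has self-intersection at least $-4s$. We prove that the constant in this bound is not optimal: the linear Harbourne constant of the plane is strictly greater than $-4$.

This follows from an improvement, quadratic in the number of lines, of Hirzebruch's bound on the average multiplicity of an arrangement. The proof studies nearest intersection points in a Hermitian metric adapted to the arrangement.

We deduce that Sommese's bound $8/3$ is an isolated value of the logarithmic Chern slope of complex line arrangements, and that $n$ complex lines have at most $(1/12-\eps)n^2$ quadruple points, for an absolute constant $\eps>0$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Overview}

The singular points of a complex line arrangement other than a pencil have average multiplicity less than four. This is a consequence of Hirzebruch's inequality~\cite{Hir83}, and it underlies two numerical bounds in the theory of algebraic surfaces. Sommese shows that the logarithmic Chern slope of an arrangement is at most $8/3$~\cite{Som84}. In connection with the bounded negativity conjecture, Bauer, Di Rocco, Harbourne, Huizenga, Lundman, Pokora and Szemberg show that the linear Harbourne constant of the plane is at least $-4$~\cite{BDH15}.

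It has been an open problem whether large arrangements come arbitrarily close to these bounds. The most negative Harbourne index known for lines is $-225/67$, attained by the Wiman arrangement~\cite{BDH15}. On the other hand, Roulleau shows that $-4$ is approached if lines are replaced by smooth cubics~\cite{Rou17}. We prove that lines approach neither bound.

We first fix some notation. Let $\A$ be an arrangement of $n\geq2$ distinct lines in $\CP^2$. The \emph{multiplicity} $m_x$ of a point $x$ is the number of lines of $\A$ through $x$, and $x$ is a \emph{vertex} if $m_x\geq2$. We denote by $t_m$ the number of vertices of multiplicity $m$, and set
\[ f_0=\sum_{m\geq2}t_m,\qquad f_1=\sum_{m\geq2}m\,t_m. \]

\begin{definition}
The \emph{defect} of $\A$ is the integer $D(\A)=4f_0-f_1+n$. We say that $\A$ is \emph{stable} if all its vertices have multiplicity less than $2n/3$.
\end{definition}

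The inequalities of Hirzebruch and of Langer~\cite{Lan03} leave room for stable arrangements in which all but $O(n)$ pairs of lines meet at quadruple points. Such arrangements would have defect $O(n)$. Our main theorem says that the defect is always quadratic.

\begin{intromain}
There is a constant $\eps_0>0$ such that every stable arrangement $\A$ of $n$ lines in $\CP^2$ satisfies $D(\A)\geq\eps_0n^2$.
\end{intromain}

Recall from~\cite{BDH15} that the \emph{linear Harbourne constant} of the plane is
\[ H_L(\CP^2)=\inf_{\A,\,Z}\ \frac{n^2-\sum_{x\in Z}m_x^2}{|Z|}, \]
where $\A$ runs over line arrangements and $Z$ over non-empty finite subsets of $\CP^2$. The numerator is the self-intersection of the strict transform of $\A$ in the blow-up of $Z$.

\begin{introH}
We have $H_L(\CP^2)>-4$.
\end{introH}

An arrangement is called \emph{non-trivial} if it has no vertex of multiplicity $n$ or $n-1$. The logarithmic Chern numbers of its complement are then positive, and are given by
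\begin{equation}\label{eq:chern}
\bar c_1^2=9-5n+3f_1-4f_0,\qquad \bar c_2=3-2n+f_1-f_0.
\end{equation}
Sommese's theorem states that $\bar c_1^2/\bar c_2\leq8/3$ for non-trivial arrangements, with equality only for the dual Hesse arrangement of nine lines, see~\cite{Som84,EFU22}. We show that this value is isolated.

\begin{introslope}
There is a constant $\eps>0$ such that every non-trivial complex line arrangement other than the dual Hesse arrangement satisfies $\bar c_1^2/\bar c_2\leq8/3-\eps$.
\end{introslope}

Eterovi\'c, Figueroa and Urz\'ua conjecture that the accumulation points of these slopes form the interval $[2,5/2]$~\cite{EFU22}. We do not prove this conjecture. To our knowledge, the theorem above is the first to lower the upper bound $8/3$ on the accumulation points. Our constants come from a compactness argument, and we give no numerical values for them.

The main theorem also has consequences in incidence geometry.

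\begin{introcount}
There is a constant $\eps>0$ with the following properties.
\begin{enumerate}
\item Every arrangement of $n$ lines in $\CP^2$ has at most $(1/12-\eps)n^2$ quadruple points.
\item Every stable arrangement of $n$ lines in $\CP^2$ has at least $(1/12+\eps)n^2$ vertices.
\end{enumerate}
\end{introcount}

With $\eps=0$, the first statement is the count of pairs of lines, and the second follows by combining the inequalities of Hirzebruch and Langer, see~\cite{dZ18}.

\smallskip
The proof passes from a global identity to a local obstruction. In suitable coordinates, the defect is $2n$ plus a sum of squares indexed by the vertices (Section~\ref{sec:squares}). If it is small, almost every vertex is therefore a quadruple point whose four directions, viewed on the Riemann sphere, nearly sum to zero. We show in Section~\ref{sec:local} that, in a region where the vertices are of this kind and close together, two lines cannot meet at a small angle. Since the space of lines is compact, a positive proportion of all pairs of lines do meet at a small angle.

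The choice of coordinates goes back to Kempf--Ness~\cite{KN79}, Barthe~\cite{Bar98} and Forster~\cite{For02}, and related scaling arguments are applied to Sylvester--Gallai problems in~\cite{DSW14}. The computation in Section~\ref{sec:squares} is the frame potential proof of Langer's inequality found by de Borbon and Panov~\cite{dBP}, with the error term retained. The vanishing of that term is the Dunkl condition of~\cite{CHL05}, see also~\cite{Pan09}. Minimal distances were used by Kelly to prove the Sylvester--Gallai theorem~\cite{Cox48}, and an extremal argument of this type is carried out over $\C$ in~\cite{EPS06}. The new ingredient here is the local obstruction, Theorem~\ref{thm:local}, which tolerates errors and involves only a bounded number of vertices.

\section{Preliminaries}

\subsection{Arrangements with a large pencil}

Since two lines meet in exactly one vertex, we have
\begin{equation}\label{eq:pairs}
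\sum_x m_x(m_x-1)=n(n-1).
\end{equation}
Here and below, sums over $x$ run over the vertices unless otherwise specified. We say that $\A$ is a \emph{pencil} if it has only one vertex. The following lemma deals with the arrangements which are not stable. Its conclusion is the inequality proved by Melchior for real arrangements~\cite{Mel41}.

\begin{lemma}\label{lem:pencil}
Suppose that $\A$ is not a pencil and has a vertex $o$ of multiplicity $M\geq n/2$. Then $3f_0-f_1\geq3$.
\end{lemma}

\begin{proof}
Let $k=n-M$, so that $1\leq k\leq M$. For a vertex $x\neq o$, write $m_x=i_x+j_x$, where $j_x\in\{0,1\}$ counts the lines of $\A$ through both $x$ and $o$. Then
\[ \sum_{x\neq o}i_xj_x=kM,\qquad \sum_{x\neq o}i_x(i_x-1)=k(k-1). \]
We have $3-i_x-j_x\geq i_xj_x-i_x(i_x-1)$. Indeed, the difference of the two sides is $(i_x-1)(i_x-2)$ if $j_x=1$, and $(i_x-1)^2+2$ if $j_x=0$. Summing gives
\[ 3f_0-f_1\geq 3-M+kM-k(k-1)=3+(k-1)(M-k)\geq3. \qedhere \]
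\end{proof}

\subsection{Angles and distances}

We equip $\C^3$ with the standard Hermitian product $\langle\,,\rangle$, and the real vector space of Hermitian operators with the Euclidean product $A\cdot B=\tr(AB)$. A point $x\in\CP^2$ is represented by a unit vector, also denoted by $x$, and $\Pi_x$ is the orthogonal projection onto $x^\perp$. A line $\ell$ is represented by a unit normal vector $u_\ell$, so that $x\in\ell$ if and only if $\langle u_\ell,x\rangle=0$. We denote by $P_\ell$ the orthogonal projection onto $\C u_\ell$. Note that $P_a\cdot P_b=|\langle u_a,u_b\rangle|^2$.

For points $x,y$ and lines $a,b$, we set
\begin{align*}
d(x,y)&=\sqrt{1-|\langle x,y\rangle|^2}=\|\Pi_x-\Pi_y\|/\sqrt2,\\
s(a,b)&=\sqrt{1-P_a\cdot P_b}=\|P_a-P_b\|/\sqrt2.
\end{align*}
These are metrics of diameter one on the plane and on the space of lines. The number $s(a,b)$ is the sine of the angle between $a$ and $b$. As $x$ runs over a line, $\Pi_x$ describes a sphere in a three-dimensional affine space. Hence every line, with the metric $d$, is isometric to a sphere of diameter one in $\R^3$ with the distance induced from $\R^3$.

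\begin{lemma}\label{lem:sine}
Let $a$ and $b$ be distinct lines and let $x\in b$. Then
\[ |\langle u_a,x\rangle|=s(a,b)\,d(x,a\cap b). \]
\end{lemma}

\begin{proof}
Let $z=a\cap b$, and choose $z^*$ so that $(z,z^*,u_b)$ is an orthonormal basis. We have $x=\lambda z+\mu z^*$ with $|\mu|=d(x,z)$. Since $u_a$ is orthogonal to $z$, we get $|\langle u_a,x\rangle|=|\mu|\,|\langle u_a,z^*\rangle|$ and $|\langle u_a,z^*\rangle|^2=1-|\langle u_a,u_b\rangle|^2$.
\end{proof}

In particular, if $\ell$ and $b$ pass through $x$ and $a$ does not, we have the law of sines
\begin{equation}\label{eq:sines}
s(a,b)\,d(x,a\cap b)=s(a,\ell)\,d(x,a\cap\ell).
\end{equation}

\subsection{Directions at a point}

For a point $x$, let $E_x$ be the space of traceless Hermitian operators on $\C^3$ which vanish on $x$. This is a Euclidean space of dimension three. The \emph{direction} at $x$ of a line $\ell$ through $x$ is the unit vector
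\[ v_\ell(x)=\sqrt2\,\bigl(P_\ell-\tfrac12\Pi_x\bigr)\in E_x. \]
For lines $a$ and $b$ through $x$, we have
\begin{equation}\label{eq:direction}
v_a(x)\cdot v_b(x)=2\,P_a\cdot P_b-1=1-2s(a,b)^2.
\end{equation}
Thus orthogonal lines have opposite directions. The \emph{imbalance} of a vertex $x$ of $\A$ is
\[ \beta(x)=\Bigl\|\sum_{\ell\in\A,\ x\in\ell}v_\ell(x)\Bigr\|. \]

\begin{definition}
Let $\delta>0$. A vertex $x$ is \emph{$\delta$-regular} if $m_x=4$ and $\beta(x)\leq\delta$.
\end{definition}

\subsection{Isotropic position}

We say that $\A$ is in \emph{isotropic position} if $\sum_{\ell\in\A}P_\ell=\frac n3\,\mathrm{Id}$. The next lemma is classical~\cite{KN79,Bar98,For02}, and we include a proof for completeness.

\begin{lemma}\label{lem:isotropic}
Every stable arrangement is projectively equivalent to an arrangement in isotropic position.
\end{lemma}

\begin{proof}
Let $M$ be the largest multiplicity. We have $2\leq M<2n/3$, and so $n>3$. By compactness of the unitary group, there is $r\in(0,1)$ with the following property. For every orthonormal basis $(e_1,e_2,e_3)$, at most $M$ lines $\ell\in\A$ satisfy $|\langle u_\ell,e_1\rangle|<r$, and at most one of these also satisfies $|\langle u_\ell,e_2\rangle|<r$.

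Consider the function $\Phi(G)=\sum_{\ell\in\A}\log\|Gu_\ell\|$ on $\mathrm{SL}_3(\C)$. Let $\lambda_1\geq\lambda_2\geq\lambda_3$ be the logarithms of the singular values of $G$. Their sum is zero. Applying the above property to a corresponding eigenbasis of $G^*G$, we get
\begin{align*}
\Phi(G)-n\log r&\geq(n-M)\lambda_1+(M-1)\lambda_2+\lambda_3\\
&=\bigl(\tfrac{2n}3-M\bigr)(\lambda_1-\lambda_2)+\bigl(\tfrac n3-1\bigr)(\lambda_2-\lambda_3).
\end{align*}
Both coefficients are positive, so $\Phi$ attains its minimum at some $G$. We replace each $u_\ell$ by $Gu_\ell/\|Gu_\ell\|$, which amounts to a projective transformation. The minimum is now attained at the identity. Differentiating along $\exp(tA)$ gives $A\cdot\sum_\ell P_\ell=0$ for every traceless Hermitian operator $A$. Hence $\sum_\ell P_\ell$ is a scalar operator, and its trace is $n$.
\end{proof}

\subsection{Neighbors}

Suppose that $\A$ is not a pencil, so that each of its lines contains at least two vertices. Let $x$ be a vertex and $\ell\in\A$ a line through $x$. We order the other vertices on $\ell$ by increasing distance from $x$, breaking ties arbitrarily. The first two, or the only one if there is just one, are called the \emph{neighbors of $x$ along $\ell$}. A \emph{neighbor} of $x$ is a neighbor along some line. This relation need not be symmetric.

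We denote by $\rho(x)$ the smallest distance from $x$ to one of its neighbors. Every other vertex joined to $x$ by a line of $\A$ is at distance at least $\rho(x)$ from $x$.

\begin{lemma}\label{lem:nearest}
Let $x$ and $y$ be distinct vertices on a line $\ell\in\A$. Let $a\in\A\setminus\{\ell\}$ pass through $y$, and let $b\in\A$ pass through $x$. Then
\[ \rho(x)\,s(a,b)\leq d(x,y)\,s(a,\ell). \]
\end{lemma}

\begin{proof}
The line $a$ does not contain $x$. Therefore $a\cap b$ is a vertex on $b$ different from $x$, and $d(x,a\cap b)\geq\rho(x)$. We conclude by~\eqref{eq:sines}.
\end{proof}

The following is the usual cone argument for nearest neighbors, as in~\cite{Sto77}.

\begin{lemma}\label{lem:degree}
There is an absolute constant $\kappa$ such that each vertex $y$ is a neighbor of at most $\kappa m_y$ vertices.
\end{lemma}

\begin{proof}
Fix a line $\ell\in\A$ through $y$, and embed it isometrically in $\R^3$ with $y$ at the origin. Cover $\R^3$ by a fixed number $\kappa_0$ of cones in each of which any two non-zero vectors form an angle less than $\pi/3$. Suppose that three distinct vertices $x_1,x_2,x_3\in\ell\setminus\{y\}$ lie in one cone, with $x_3$ the farthest from $y$. For $i=1,2$, we have
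\[ \|x_3-x_i\|^2<\|x_3\|^2+\|x_i\|^2-\|x_3\|\,\|x_i\|\leq\|x_3\|^2. \]
Hence $y$ is not a neighbor of $x_3$ along $\ell$. Each cone thus contains at most two vertices having $y$ as a neighbor along $\ell$, and we can take $\kappa=2\kappa_0$.
\end{proof}

\section{The defect as a sum of squares}\label{sec:squares}

In this section, we express the defect in terms of the multiplicities and imbalances of the vertices.

\begin{proposition}\label{prop:squares}
If $\A$ is in isotropic position, then
\begin{align}
\sum_x\beta(x)^2&=f_1-n-\frac{n^2}3,\label{eq:langer}\\
D(\A)&=2n+\frac14\sum_x\Bigl((m_x-4)^2+3\beta(x)^2\Bigr).\label{eq:squares}
\end{align}
\end{proposition}

\begin{proof}
Summing over ordered pairs of distinct lines of $\A$, we have
\[ \sum_{a\neq b}P_a\cdot P_b=\Bigl\|\frac n3\,\mathrm{Id}\Bigr\|^2-n=\frac{n^2}3-n. \]
Each such pair meets in exactly one vertex. By~\eqref{eq:direction}, it follows that
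\[ \sum_x\beta(x)^2=f_1+\sum_{a\neq b}(2\,P_a\cdot P_b-1)=f_1+\frac{2n^2}3-2n-n(n-1), \]
which is~\eqref{eq:langer}. Since $(m-4)^2=m(m-1)-7m+16$, equation~\eqref{eq:pairs} gives
\[ \sum_x(m_x-4)^2=n^2-n-7f_1+16f_0. \]
Adding three times~\eqref{eq:langer}, we find that the sum in~\eqref{eq:squares} is $16f_0-4f_1-4n=4D(\A)-8n$.
\end{proof}

The non-negativity of the right-hand side of~\eqref{eq:langer} is Langer's inequality.

\section{Small angles at regular vertices}\label{sec:local}

This section contains the local part of the proof. We will need two facts about quadruples of unit vectors.

\begin{lemma}\label{lem:rhombus}
Four unit vectors in a Euclidean plane whose sum is zero form two pairs of opposite vectors.
\end{lemma}

\begin{proof}
View them as complex numbers $z_1,\dots,z_4$ of modulus one. Then $\sum z_i=0$ and $\sum z_i^{-1}=0$, so the polynomial $\prod(T-z_i)$ is even.
\end{proof}

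\begin{lemma}\label{lem:square}
Let $(e,e',w)$ be an orthonormal basis of\/ $\R^3$. Let $v_1,v_2,v_3$ be unit vectors such that $e+v_1+v_2+v_3=0$ and
\[ v_i\cdot e'\geq v_i\cdot e,\qquad v_i\cdot(-e')\geq v_i\cdot e\qquad\text{for }i=1,2,3. \]
Then $\{v_1,v_2,v_3\}=\{-e,w,-w\}$.
\end{lemma}

\begin{proof}
Write $v_i=-\xi_ie+\eta_ie'+\zeta_iw$. The inequalities say that $\xi_i\geq|\eta_i|$. After renumbering, we can assume $\zeta_1\zeta_2\geq0$. From $\|v_1+v_2\|=\|v_3+e\|$ we get $v_1\cdot v_2=v_3\cdot e$, that is,
\[ (\xi_1\xi_2+\eta_1\eta_2)+\zeta_1\zeta_2+\xi_3=0. \]
The three terms are non-negative, and so they vanish. In particular $\xi_3=\eta_3=0$, and $v_3=\pm w$. Moreover, one of $\zeta_1,\zeta_2$ is zero, say $\zeta_1$. Then $\zeta_2=-\zeta_3=\mp1$. Hence $v_2=-v_3$, and finally $v_1=-e$.
\end{proof}

\begin{theorem}\label{thm:local}
There is a constant $\delta\in(0,1)$ with the following property. Let $\A$ be an arrangement which is not a pencil, and let $q$ be a vertex such that
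\begin{enumerate}
\item\label{it:regular} the vertex $q$, its neighbors, and the neighbors of its neighbors are all $\delta$-regular;
\item\label{it:close} $\rho(q)\leq\delta$.
\end{enumerate}
Then $s(a,b)>\delta$ for any two distinct lines $a,b\in\A$ through $q$.
\end{theorem}

\begin{proof}
Suppose not. Then there is a sequence of arrangements $\A_k$ with vertices $q_k$ which satisfy the two hypotheses, but not the conclusion, for numbers $\delta_k\to0$. We drop the index $k$. All the lines named below belong to $\A_k$, and all limits are taken as $k\to\infty$. We choose only finitely many sequences of vertices, lines and unit vectors, and we pass to subsequences so that they all converge.

Let $o$ be the limit of $q$. Every vertex we use will converge to $o$. A line $\ell$ through such a vertex converges to a line through $o$, whose direction we denote by $v_\ell\in E_o$ and call the \emph{limit direction} of $\ell$. By~\eqref{eq:direction}, any two such lines satisfy
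\begin{equation}\label{eq:limit}
s(a,b)^2\longrightarrow\frac{1-v_a\cdot v_b}2.
\end{equation}
At a $\delta_k$-regular vertex converging to $o$, the four limit directions sum to zero.

\smallskip
\emph{Step 1: the directions at $q$.}
Two of the four lines through $q$ have the same limit direction. Since the four unit vectors sum to zero, the two remaining lines both have the opposite limit direction.

Let $p$ be a neighbor of $q$ with $d(q,p)=\rho(q)$. By~\eqref{it:close}, $p$ converges to $o$. Let $h$ be the line joining $q$ and $p$, and set $v=v_h$. We name the other lines through $q$ as $h',g,g'$, in such a way that
\[ v_h=v_{h'}=v,\qquad v_g=v_{g'}=-v. \]

\smallskip
\emph{Step 2: the directions at $p$.}
Let $a_1,a_2,a_3$ be the lines through $p$ other than $h$. Since $d(q,p)=\rho(q)$, Lemma~\ref{lem:nearest} gives $s(a_i,b)\leq s(a_i,h)$ for every line $b$ through $q$. Equivalently,
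\begin{equation}\label{eq:exact}
P_{a_i}\cdot(P_b-P_h)\geq0.
\end{equation}
Taking $b=g$ and passing to the limit, we get $v_{a_i}\cdot v\leq0$ for $i=1,2,3$.

We next take $b=h'$, and normalize before passing to the limit. The unit vector
\[ W=\frac{P_{h'}-P_h}{\|P_{h'}-P_h\|}\in E_q \]
converges to a unit vector $w\in E_o$. We have $P_h\cdot W=-s(h,h')/\sqrt2\to0$, and $P_{a_i}\cdot W\geq0$ by~\eqref{eq:exact}. Since $\Pi_o\cdot w=0$, this gives $v\cdot w=0$ and $v_{a_i}\cdot w\geq0$. But $v_{a_1}+v_{a_2}+v_{a_3}=-v$, so all the products $v_{a_i}\cdot w$ vanish.

The four limit directions at $p$ thus lie in the plane $w^\perp$. By Lemma~\ref{lem:rhombus}, after renumbering, $v_{a_3}=-v$ and $v_{a_2}=-v_{a_1}$. As both $v_{a_1}\cdot v$ and $v_{a_2}\cdot v$ are non-positive, they are zero. We set $a=a_3$ and $v'=v_{a_1}$. Then $(v,v',w)$ is an orthonormal basis of $E_o$, the limit directions at $p$ are $\pm v$ and $\pm v'$, and $v_a=-v$.

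\smallskip
\emph{Step 3: the scale at $p$.}
We apply Lemma~\ref{lem:nearest} with $x=p$ and $y=q$, to the line $h'$ through $q$ and the line $a$ through $p$. This gives $\rho(p)\,s(h',a)\leq\rho(q)\,s(h',h)$. By~\eqref{eq:limit}, we have $s(h',a)\to1$ and $s(h',h)\to0$. Therefore,
\begin{equation}\label{eq:scale}
\rho(p)/\rho(q)\longrightarrow0.
\end{equation}

\smallskip
\emph{Step 4: the neighbors of $p$.}
We call a sequence of neighbors $y$ of $p$ \emph{tight} if $d(p,y)/\rho(p)\to1$. Suppose that $y$ is a tight neighbor of $p$ along a line $\ell$. We claim that
\begin{itemize}
\item[(a)] the limit directions at $y$ are $\pm v_\ell$ and $\pm w$;
\item[(b)] along every line $b\neq\ell$ through $p$, the vertex $p$ has two neighbors, and both are tight.
\end{itemize}

The vertex $y$ converges to $o$, and it is $\delta_k$-regular by~\eqref{it:regular}. Let $c\neq\ell$ be a line through $y$ and $b$ any line through $p$. Lemma~\ref{lem:nearest} gives
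\[ s(c,b)\leq\frac{d(p,y)}{\rho(p)}\,s(c,\ell), \]
and so $v_c\cdot v_b\geq v_c\cdot v_\ell$ in the limit. By Step~2, the limit directions at $p$ can be written as $\pm v_\ell$ and $\pm e'$, with $(v_\ell,e',w)$ orthonormal. Now (a) follows from Lemma~\ref{lem:square}.

To prove (b), let $c_+$ and $c_-$ be the lines through $y$ with limit directions $w$ and $-w$. They do not contain $p$, and their common point $y$ is not on $b$. Hence $b\cap c_+$ and $b\cap c_-$ are two distinct vertices on $b$, both different from $p$. Since $w$ is orthogonal to $v_\ell$ and $v_b$, the numbers $s(c_\pm,\ell)$ and $s(c_\pm,b)$ all converge to $1/\sqrt2$. By~\eqref{eq:sines},
\[ \frac{d(p,b\cap c_\pm)}{\rho(p)}=\frac{d(p,y)}{\rho(p)}\cdot\frac{s(c_\pm,\ell)}{s(c_\pm,b)}\longrightarrow1. \]
The distances from $p$ to its two neighbors along $b$ lie between $\rho(p)$ and the larger of the two numbers $d(p,b\cap c_\pm)$. This proves (b).

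A neighbor of $p$ at distance $\rho(p)$ is tight. If it does not lie on $a$, then (b) shows that $p$ has two tight neighbors along $a$. If it lies on $a$, then (b) provides a tight neighbor along $h$, and a second application of (b) gives the same conclusion. We denote the two tight neighbors of $p$ along $a$ by $y_1$ and $y_2$.

\smallskip
\emph{Step 5: a fifth line through $q$.}
By (a), for $j=1,2$ there is a line $h_j\neq a$ through $y_j$ with limit direction $-v_a=v$. The lines $h,h_1,h_2$ are distinct, because they meet $a$ in the distinct points $p,y_1,y_2$. We show that $h_j$ passes through $q$ for large $k$.

Let $p^*$ be the point of $h$ orthogonal to $p$. We write $q=\lambda p+\mu p^*$, with $|\lambda|\leq1$ and $|\mu|=\rho(q)$. Lemma~\ref{lem:sine}, applied to $p\in a$ and to $p^*\in h$, gives
\[ |\langle u_{h_j},p\rangle|\leq d(p,y_j),\qquad |\langle u_{h_j},p^*\rangle|\leq s(h_j,h). \]
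For large $k$ we have $h_j\neq g$, and the same lemma applied to $q\in g$ yields
\[ s(h_j,g)\,\frac{d(q,h_j\cap g)}{\rho(q)}=\frac{|\langle u_{h_j},q\rangle|}{\rho(q)}\leq\frac{d(p,y_j)}{\rho(q)}+s(h_j,h). \]
The first term on the right tends to zero by~\eqref{eq:scale}, since $y_j$ is tight. By~\eqref{eq:limit}, we have $s(h_j,h)\to0$ and $s(h_j,g)\to1$. For large $k$, the vertex $h_j\cap g$ is therefore at distance less than $\rho(q)$ from $q$. As it lies on $g$, it must be $q$ itself.

We have found five distinct lines $h,h_1,h_2,g,g'$ through $q$. This contradicts $m_q=4$.
\end{proof}

\section{Proof of the main theorem}

We now combine the results of the two previous sections.

\begin{theorem}\label{thm:main}
There is a constant $\eps_0>0$ such that every stable arrangement $\A$ of $n$ lines in $\CP^2$ satisfies $D(\A)\geq\eps_0n^2$.
\end{theorem}

\begin{proof}
A stable arrangement is not a pencil, and by Lemma~\ref{lem:isotropic} we can assume that $\A$ is in isotropic position. Set $D=D(\A)$. By Proposition~\ref{prop:squares},
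\begin{equation}\label{eq:budget}
n\leq D/2,\qquad\sum_x\Bigl((m_x-4)^2+3\beta(x)^2\Bigr)\leq4D.
\end{equation}
Let $\delta$ be the constant of Theorem~\ref{thm:local}. All the implied constants below are absolute.

Let $B_0$ be the set of vertices which are not $\delta$-regular. If $m_x\neq4$, then $m_x^2\leq25(m_x-4)^2$. If $m_x=4$ and $\beta(x)>\delta$, then $m_x^2\leq16\,\delta^{-2}\beta(x)^2$. Hence~\eqref{eq:budget} gives
\[ \sum_{x\in B_0}m_x^2\leq100\,\delta^{-2}D. \]
Let $B_1$ be the set of $\delta$-regular vertices with a neighbor in $B_0$, and $B_2$ the set of $\delta$-regular vertices with a neighbor in $B_1$. By Lemma~\ref{lem:degree},
\[ |B_1|\leq\kappa\sum_{x\in B_0}m_x=O(D),\qquad |B_2|\leq4\kappa\,|B_1|=O(D). \]
Finally, let $B_3$ be the set of $\delta$-regular vertices $x$ with $\rho(x)>\delta$. The elements of $B_3$ on a given line of $\A$ are at mutual distances greater than $\delta$ on a sphere of diameter one, so their number is bounded. Therefore $|B_3|=O(n)=O(D)$. The vertices in $B_1$, $B_2$ and $B_3$ have multiplicity four. Setting $B=B_0\cup B_1\cup B_2\cup B_3$, we obtain
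\[ \sum_{x\in B}m_x^2=O(D). \]

Let $N$ be the number of ordered pairs $(a,b)$ of distinct lines of $\A$ with $s(a,b)\leq\delta$. Every vertex outside $B$ satisfies the two hypotheses of Theorem~\ref{thm:local}. Each of these $N$ pairs thus meets in a vertex of $B$, and so $N=O(D)$.

On the other hand, the space of all lines in $\CP^2$ is compact. We partition it into a fixed number $K$ of subsets of diameter at most $\delta$ for the metric $s$. If these contain $n_1,\dots,n_K$ lines of $\A$, then
\[ N\geq\sum_{i=1}^Kn_i(n_i-1)\geq\frac{n^2}K-n. \]
We conclude that $n^2\leq K(N+n)=O(D)$.
\end{proof}

\section{Harbourne constants, Chern slopes and incidences}

We deduce the remaining results stated in the overview. Throughout this section, $\eps_0$ is a constant as in Theorem~\ref{thm:main}, chosen so that $\eps_0\leq1/6$.

\begin{theorem}\label{thm:H}
We have $H_L(\CP^2)>-4$.
\end{theorem}

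\begin{proof}
Set $\gamma=4-2\eps_0$, so that $3<\gamma<4$. We first check that every arrangement satisfies $f_1-n\leq\gamma f_0$. For a stable arrangement, this follows from Theorem~\ref{thm:main}, since $D(\A)\geq\eps_0n^2\geq2\eps_0f_0$. For a pencil, $f_1=n$. In all other cases, Lemma~\ref{lem:pencil} gives $f_1\leq3f_0$.

Let $Z$ be a non-empty finite set of points. The number $\gamma-m_x^2$ is negative if $x$ is a vertex, and positive otherwise. By~\eqref{eq:pairs}, the sum of $m_x^2$ over the vertices is $n^2-n+f_1$. Hence
\[ n^2+\sum_{x\in Z}(\gamma-m_x^2)\ \geq\ n^2+\sum_{x\text{ vertex}}(\gamma-m_x^2)=\gamma f_0-(f_1-n)\geq0. \]
The left-hand side is also positive for a single line. We conclude that $H_L(\CP^2)\geq-\gamma$.
\end{proof}

\begin{theorem}\label{thm:slope}
There is a constant $\eps>0$ such that every non-trivial complex line arrangement other than the dual Hesse arrangement satisfies $\bar c_1^2/\bar c_2\leq8/3-\eps$.
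\end{theorem}

\begin{proof}
From~\eqref{eq:chern}, we get
\[ 5\bar c_2-2\bar c_1^2=3f_0-f_1-3,\qquad 8\bar c_2-3\bar c_1^2=D(\A)-2n-3. \]
If $\A$ is not stable, the first identity and Lemma~\ref{lem:pencil} show that the slope is at most $5/2$.

Suppose that $\A$ is stable. We have $\bar c_2\leq\sum_x(m_x-1)\leq n^2/2$ by~\eqref{eq:pairs}. Choose $n_0$ such that $2n+3\leq\eps_0n^2/2$ for all $n\geq n_0$. For such $n$, Theorem~\ref{thm:main} gives
\[ 8\bar c_2-3\bar c_1^2\geq\eps_0n^2/2\geq\eps_0\bar c_2, \]
and the slope is at most $(8-\eps_0)/3$. For $n<n_0$, the slope takes only finitely many values. By Sommese's theorem, those coming from arrangements other than the dual Hesse arrangement are less than $8/3$.
\end{proof}

\begin{theorem}\label{thm:count}
There is a constant $\eps>0$ with the following properties.
\begin{enumerate}
\item Every arrangement of $n$ lines in $\CP^2$ has at most $(1/12-\eps)n^2$ quadruple points.
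\item Every stable arrangement of $n$ lines in $\CP^2$ has at least $(1/12+\eps)n^2$ vertices.
\end{enumerate}
\end{theorem}

\begin{proof}
We take $\eps=\eps_0/12$. By~\eqref{eq:pairs},
\[ n^2-12t_4=n+\sum_{x\,:\,m_x\neq4}m_x(m_x-1). \]
For the first statement, we must show that this number is at least $\eps_0n^2$. Since $m(m-1)\geq4-m$ for $m\geq2$, it is at least $D(\A)$, and Theorem~\ref{thm:main} settles the stable case. Otherwise there is a vertex of multiplicity $M\geq2n/3$. If $M\neq4$, the number is at least $n+M(M-1)\geq M^2\geq4n^2/9$. If $M=4$, then $n\leq6$, and it is at least $n\geq n^2/6$.

For the second statement, Lemma~\ref{lem:isotropic} and~\eqref{eq:langer} give $f_1-n\geq n^2/3$. Hence $4f_0=D(\A)+f_1-n\geq(\eps_0+1/3)n^2$.
\end{proof}

\section{Discussions}

\subsection{Examples}

The following examples explain the roles of the different hypotheses.

\subsubsection{An unstable arrangement with linear defect}
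Take $n-1$ lines through a point and one further line. Then $f_0=n$ and $f_1=3(n-1)$, so that $D(\A)=2n+3$. Some bound on the multiplicities is therefore needed in Theorem~\ref{thm:main}.

\subsubsection{Large arrangements without imbalance}
For $r\geq3$, the Fermat arrangement
\[ (z_0^r-z_1^r)(z_1^r-z_2^r)(z_2^r-z_0^r)=0 \]
consists of $n=3r$ lines. Its vertices are the three coordinate points, of multiplicity $r$, and $r^2$ further triple points. Hence $f_1=n+n^2/3$, and by~\eqref{eq:langer} all the imbalances vanish in isotropic position. The imbalances alone thus admit no positive lower bound, and the terms $(m_x-4)^2$ in~\eqref{eq:squares} cannot be discarded.

\subsubsection{Arrangements with large regular regions}
Let $\omega=e^{2\pi i/3}$, and consider the affine lines in $\C^2$ on which one of the forms
\[ z_1,\quad z_2,\quad z_1-z_2,\quad z_1+\omega z_2 \]
takes a constant value in $\Z[\omega]$. This is the lift of Hirzebruch's arrangement of four elliptic curves on an abelian surface~\cite{Hir84}. The determinant of any two of the forms is a unit of $\Z[\omega]$, so every intersection point is quadruple. After a linear change of coordinates, the four directions at the origin are the vertices of a regular tetrahedron.

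Keep the lines which meet a large ball centered at the origin, and apply a homothety of small ratio. For any given $\delta$, we obtain in this way a finite arrangement in which the origin satisfies both hypotheses of Theorem~\ref{thm:local}. These hypotheses are therefore not contradictory in themselves. The main theorem also relies on the presence of many pairs of lines meeting at a small angle.

\subsection{Optimal constants}

For real lines, Melchior's inequality gives the optimal bounds $-3$ for the Harbourne constant and $5/2$ for the Chern slope~\cite{BDH15,EFU22}. Over $\C$, Theorem~\ref{thm:H} and the Wiman arrangement give
\[ -4<H_L(\CP^2)\leq-\frac{225}{67}. \]
The exact value remains unknown. Our local argument applies only near the equality case of~\eqref{eq:squares}, and so it does not reach the constants predicted by the conjecture of Eterovi\'c, Figueroa and Urz\'ua. That conjecture leads to the following question.

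\begin{question}
Does Melchior's inequality hold asymptotically over $\C$? That is, do stable arrangements satisfy $f_1\leq3f_0+o(n^2)$ as $n\to\infty$?
\end{question}

\end{document}
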